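\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\tR}{\tilde{\mathbb{R}}}
\newcommand{\tC}{\tilde{\mathbb{C}}}
\newcommand{\tK}{\tilde{K}_G}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\Hty}{\mathcal{H}}
\newcommand{\mb}{\bar{\mu}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title{Lattice spectra and the Taylor invariant of exotic $\R^4$'s}
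\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $n$-fold end sum of an exotic $\R^4$ obtained from a nucleus of the $K3$
surface has Taylor invariant exactly $n$. This is the value predicted by the
$11/8$-conjecture, while the $10/8$-theorem gives only about $2n/3$. The proof uses the
lattice model of the Seiberg--Witten Floer spectrum to establish a sharp inequality for spin
fillings of connected sums of almost-rational homology spheres. We also deduce that a closed
spin $4$-manifold containing $k$ disjoint copies of the Milnor fiber $M(2,3,11)$ satisfies
$b^+\geq -\sigma/8+k$.
\end{abstract}
\maketitle

\section{Introduction}

Furuta's theorem \cite{Furuta} says that a closed spin $4$-manifold of signature $-16p<0$ has
$b^+\geq 2p+1$. The $11/8$-conjecture asks for $b^+\geq 3p$, as attained by sums of $K3$
surfaces. Later work has improved the additive constant in Furuta's bound, and
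Hopkins, Lin, Shi, and Xu \cite{HLSX} have shown that the existence of a
$\Pin(2)$-equivariant map of spheres cannot improve the slope. Invariants that count the
hyperbolic summands needed to carry out a topological construction smoothly tend to inherit
this gap between $2p$ and $3p$.

A basic example is the invariant introduced by Taylor \cite{Taylor}. For a smoothing $\cR$ of
$\R^4$, set
\[
\gamma(\cR)=\sup_K\ \min_N\ \tfrac12\, b_2(N).
\]
Here $K$ runs over compact codimension-zero submanifolds of $\cR$, and $N$ runs over closed
spin $4$-manifolds of signature zero in which $K$ embeds smoothly. No condition is placed on
$\pi_1(N)$. Taylor showed that $\gamma$ is subadditive under the end sum $\natural$, and used
Furuta's theorem to show that it takes arbitrarily large finite values; see also \cite{BE}.

This method does not determine the value of $\gamma$ on a long end sum. The $K3$ surface
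contains three disjoint copies of the nucleus $N(2)$ \cite{GM}. Representing the homology of
$N(2)$ by Casson handles produces an exotic $\cR\subset S^2\times S^2$, and cutting and
pasting in $\#^kK3$ gives
\begin{equation}\label{eq:old}
2k+1\ \leq\ \gamma(\natural^{3k}\cR)\ \leq\ 3k .
\end{equation}
The $11/8$-conjecture would force equality on the right. To our knowledge, the Taylor
invariants of the iterated end sums of an exotic $\R^4$ with $0<\gamma<\infty$ have not been
determined in any example.

In this paper we solve this problem for $\cR$, without assuming the conjecture. Our starting
point is the idea of Dai, Sasahira, and Stoffregen \cite{DSS} that the Seiberg--Witten Floer
spectrum of a plumbed manifold can be assembled from spheres, one for each point on a path of
characteristic vectors, glued by homotopies along the edges. For a connected sum the path
becomes a cube. The spheres over its faces grow with the codimension, and we use all
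codimensions at once to recover the third that is lost in \eqref{eq:old}.

\subsection{Statement of results}

Let $N(2k)$ be the Gompf nucleus of the elliptic surface $E(2k)$ \cite{GS}. It is simply
connected and spin, its intersection form is hyperbolic of rank two, and its boundary is
$-\Sigma(2,3,12k-1)$. In Section~\ref{sec:taylor} we recall how a choice of Casson handles in
$N(2k)$ determines a smoothing $\cR_k$ of $\R^4$. The manifold $\cR$ above is $\cR_1$.

\begin{theorem}\label{thm:taylor}
For all positive integers $n,k_1,\dots,k_n$, and all choices of Casson handles,
\[
\gamma(\cR_{k_1}\natural\cdots\natural\,\cR_{k_n})=n .
\]
In particular, $\gamma(\natural^n\cR)=n$ for every $n$.
\end{theorem}

This follows from an inequality for spin fillings. An \emph{AR homology sphere} will mean an
integer homology sphere bounding a negative-definite almost-rational plumbing \cite{Nemethi},
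oriented as that boundary. All Brieskorn spheres are examples. Such a manifold $Y$ has a
graded root with a reflection $J$, and we write $\mb(Y)$ for its Neumann--Siebenmann
invariant.

\begin{definition}
An AR homology sphere is \emph{forked} if the highest $J$-invariant vertex of its graded root
is not a leaf.
\end{definition}

The spheres $\Sigma(2,3,12k-1)$ and $\Sigma(3,5,7)$ are forked and have $\mb=0$; see
Section~\ref{sec:lattice}.

\begin{theorem}\label{thm:main}
Let $Y_1,\dots,Y_n$ be forked AR homology spheres. Let $W$ be a compact, connected, smooth
spin $4$-manifold whose boundary is $-(Y_1\#\cdots\#Y_n)$ or $-(Y_1\sqcup\cdots\sqcup Y_n)$.
Then
\[
b^+(W)\ \geq\ n-\frac{\sigma(W)}{8}-\sum_{i=1}^n\mb(Y_i).
\]
\end{theorem}
\noindent
Boundary connected sums of nuclei attain equality. For closed manifolds, we obtain:

\begin{corollary}\label{cor:closed}
Let $X$ be a closed connected spin $4$-manifold of signature $-16p$. Suppose $X$ contains $k$
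disjoint copies of the Milnor fiber $M(2,3,11)$ with its complex orientation. Then
\[
b^+(X)\geq 2p+k .
\]
In particular, $X$ satisfies the $11/8$-inequality if $k\geq p\geq 0$.
\end{corollary}
\noindent
This is sharp for $\#^pK3$. We do not prove the $11/8$-conjecture itself, since there is no
reason for a general spin manifold to contain these submanifolds.

Theorem~\ref{thm:main} applies to two other stabilization problems. Matsumoto's
\emph{bounding genus} \cite{Matsumoto} of a homology sphere of Rokhlin invariant zero is the
least $m$ for which it bounds a spin manifold with $H_1=0$ and $b^+=b^-=m$. The smooth
\emph{stabilizing number} $\operatorname{sn}(K)$ of a knot \cite{CN} is the least $m$ for
which $K$ bounds a null-homologous smooth disk in punctured $\#^m(S^2\times S^2)$.

\begin{corollary}\label{cor:genus}
The connected sum of $n$ copies of $\Sigma(2,3,11)$ has bounding genus $n$. If $\Delta_n$ is
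the contractible topological $4$-manifold that it bounds, then
$\Delta_n\mathbin{\#}m(S^2\times S^2)$ is smoothable if and only if $m\geq n$.
\end{corollary}

\begin{corollary}\label{cor:knots}
The connected sum of $n$ copies of the topologically slice pretzel knot $P(-3,5,7)$ has
$\operatorname{sn}\geq n/2$.
\end{corollary}

We now compare these results with earlier work. The relative $10/8$-inequality and the
invariant $\kappa$ are due to Manolescu \cite{ManInt}, who also computed the Floer spectrum of
$\Sigma(2,3,11)$. Recent results on spin fillings include those of Hakamada \cite{Hakamada}
and Ue \cite{Ue}. Smooth lower bounds for stabilizing numbers were obtained by Konno,
Miyazawa, and Taniguchi \cite{KMT}.

The closest result to Theorem~\ref{thm:main} is \cite[Corollary 1.5]{DSS}, which calculates
$\kappa$ for sums of an even number of projective AR homology spheres satisfying
$\delta+\mb\geq2$, where $\delta$ is the Fr\o yshov invariant. For such summands, our
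inequality can also be extracted from that calculation. However, the hypothesis fails for
$\Sigma(2,3,12k-1)$ and $\Sigma(3,5,7)$, where $\delta+\mb=1$, and hence for every example
above. Our argument is independent of that calculation and removes both of its
restrictions; see Remark~\ref{rem:kappa}.

Daemi, Liu, and Miller Eismeier \cite{DLM} have recently bounded $b^\pm$ using mod $2$
instanton homology. Their inequality needs no spin structure, and it may give another route
to Corollaries~\ref{cor:genus} and~\ref{cor:knots}. It has no signature term and assumes that
$H_1$ has no $2$-torsion, so it does not give Corollary~\ref{cor:closed} or apply to the
arbitrary manifolds $N$ in the definition of $\gamma$.

\subsection*{Organization}
Section~\ref{sec:overview} outlines the argument. Section~\ref{sec:review} states the results
that we quote from Floer theory and equivariant $K$-theory. In Section~\ref{sec:A} we map a
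small lattice complex into the Floer spectrum of a forked sphere, and in
Section~\ref{sec:cube} we study its smash powers and prove Theorem~\ref{thm:main}. The
remaining results are proved in Section~\ref{sec:applications}.

\section{Overview and Sketch of Proof}\label{sec:overview}

Write $G=\Pin(2)=S^1\cup jS^1$. This acts on $\bH$ by left multiplication, and on $\tR$ and
$\tC=\tR\otimes\C$ through the sign character of $G/S^1$.

\medskip\noindent\emph{The cube.}
Let $A$ be the $G$-space consisting of an interval with a sphere $S^{\C}$ at each end, the two
ends being exchanged by $j$. If $Y$ is forked, the middle of its lattice path gives a map from
a suspension of $A$ to $\SWF(Y)$. A filling $W$ as in Theorem~\ref{thm:main} then gives a
stable map
\[
\Sigma^{p\bH}A^{\wedge n}\longrightarrow S^{b^+(W)\tR},
\]
where $p$ records the signature. The space $A^{\wedge n}$ lies over the cube $[-1,1]^n$, with
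a sphere of complex dimension $c$ over each face of codimension $c$.

\medskip\noindent\emph{Quaternionic spheres.}
If the spheres at the ends of $A$ had complex dimension two, they could be regarded as
quaternionic, as is done in \cite[Section 7]{DSS}. This is not possible in our case. Instead,
we project one generic quaternionic matrix onto the complex lines that are present over each
face. This places a copy of $S^{l\bH}$ over all faces of codimension at least $2l$, and these
copies are nested as $l$ varies.

\medskip\noindent\emph{Divisibility.}
For $n=2m$, we obtain a map to $A^{\wedge n}$ from a space made of $m$ Thom spaces. The $e$th
of these contributes the product of the Euler classes of $(e-1)\tC$ and $(m-e)\bH$. Both
$\tC$ and $\bH$ have Euler class with character $2$ at $j$, so every contribution has
character $2^{m-1}$. Comparing with the Euler class of $b^+(W)\tR$ gives the inequality up to
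a constant, which we remove by taking powers.

\section{Review of Floer Spectra and Lattice Spectra}\label{sec:review}

\subsection{Floer spectra}
We work in the stable category $\mathfrak{C}_G$ of \cite[Section 3.1]{DSS}. Its objects are
finite pointed $G$-complexes, formally suspended by integer multiples of $\tR$ and rational
multiples of $\bH$. There are no morphisms between two objects unless their formal multiples
of $\bH$ differ by an integer. The $G$-fixed set of every object below is stably $S^0$. We
call a morphism \emph{odd} if its degree on $G$-fixed sets is odd. Isomorphisms are odd, as
are composites and smash products of odd morphisms.

A homology sphere $Y$ has a Floer spectrum $\SWF(Y)\in\mathfrak{C}_G$, with
$\SWF(S^3)=S^0$. We use two of its properties.
\begin{enumerate}
\item[(F1)] \cite{ManSWF,ManInt} A spin cobordism $W$ from $Y_0$ to $Y_1$ with $b_1(W)=0$
induces a morphism
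\[
\Sigma^{-(\sigma(W)/16)\bH}\SWF(Y_0)\longrightarrow\Sigma^{b^+(W)\tR}\SWF(Y_1)
\]
of degree $\pm1$ on $G$-fixed sets.
\item[(F2)] \cite[Section 3]{DSS} There is an isomorphism
$\SWF(Y_1\#Y_2)\cong\SWF(Y_1)\wedge\SWF(Y_2)$.
\end{enumerate}

\subsection{The lattice model}\label{sec:lattice}
Let $Y$ be an AR homology sphere with plumbing graph $\Gamma$. A characteristic vector $k$ has
weight $\wt(k)=(k^2+|\Gamma|)/4$, and the weight of an edge is the smaller weight of its
endpoints. Fix a path $\ell$ of characteristic vectors and a sufficiently negative $h\in2\Z$.
The space $\Hty(\ell)$ has a sphere of complex dimension $(\wt(k)-h)/2$ for each vertex $k$ of
$\ell$. For each edge it has a cylinder on the sphere of the corresponding dimension,
attached at both ends by the standard inclusions.

By \cite[Sections 6.1 and 6.2]{DSS}, one can choose
$\ell=\ell_+\cup\ell_0\cup\ell_-$ with the following properties.
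\begin{itemize}
\item The outer segments $\ell_+$ and $\ell_-$ are exchanged by $k\mapsto-k$, and the weight
is constant on the middle segment $\ell_0$. It is equal there to the weight of the Wu class,
which is $-2\mb(Y)$.
\item The vertices of the graded root in grading $t$ are the components of the part of $\ell$
on which $\wt\geq t$. The involution $J$ is induced by reversing $\ell$.
\end{itemize}
Choose $h$ so that $r=(-2\mb(Y)-h)/4$ is an integer. One makes $\Hty(\ell)$ into a $G$-space
by taking the part over $\ell_0$ to be $[-1,1]_+\wedge S^{r\bH}$, with $j$ reflecting the
interval, and the part over $\ell_+\cup\ell_-$ to be $G_+\wedge_{S^1}\Hty(\ell_+)$.

\begin{theorem}[{\cite[Theorem 1.2]{DSS}}]\label{thm:DSS}
There is an isomorphism $\SWF(Y)\cong\Sigma^{(h/4)\bH}\Hty(\ell)$ in $\mathfrak{C}_G$.
\end{theorem}

The highest $J$-invariant vertex of the root is the component of $\{\wt\geq-2\mb(Y)\}$ that
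contains $\ell_0$. Thus $Y$ is forked exactly when this component contains a point of weight
greater than $-2\mb(Y)$.

The root of $\Sigma(2,3,12k-1)$ has $2k$ leaves in grading $2$, which are exchanged in pairs
and all join in grading $0$; see \cite{Tweedy}. So this sphere is forked and has $\mb=0$. For
$\Sigma(3,5,7)$ we use the description of \cite{CK}. The $\tau$-function increases by one at
the elements $0,15,21,30$ of the semigroup $\langle15,21,35\rangle$ in $[0,34]$, and
decreases by one at their reflections $34,19,13,4$. Its successive values are
\[
0,\ 1,\ 0,\ -1,\ 0,\ -1,\ 0,\ 1,\ 0 .
\]
The two highest leaves correspond to the entries $-1$. They are exchanged by $J$ and join one
step lower, so $\Sigma(3,5,7)$ is forked. It is the double branched cover of the Montesinos
knot $P(-3,5,7)$, which has Alexander polynomial one and hence signature zero. Therefore
$\mb(\Sigma(3,5,7))=0$ \cite[Section 7.2]{Saveliev}.

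\subsection{Equivariant $K$-theory}
Regard $\bH$ as a complex representation using right multiplication by $i$. The ring $R(G)$ is
generated by the Euler classes $w=\Lambda_{-1}(\tC)$ and $z=\Lambda_{-1}(\bH)$ \cite{ManInt}.
Taking characters at $j$ gives a ring homomorphism
\[
\chi\colon R(G)\to\Z,\qquad \chi(w)=\chi(z)=2 .
\]
For a complex representation $U$, multiplication by the Bott class $b_U\in\tK(S^U)$ gives
isomorphisms $\tK(Z)\cong\tK(S^U\wedge Z)$. The class $b_U$ restricts to $\Lambda_{-1}(U)$ at
the origin. Since $K^1_G(\mathrm{pt})=0$, the unit sphere $S(m\tC)$ has
\begin{equation}\label{eq:gysin}
K_G(S(m\tC))=R(G)/(w^m).
\end{equation}

We will use tom Dieck's character formula, following its application to the $10/8$-theorem by
Bryan \cite{Bryan}. Let $U=\C^a\oplus b\tC\oplus c\bH$ and $U'=\C^a\oplus b'\tC\oplus c'\bH$,
where $G$ acts trivially on $\C^a$. If $f\colon S^U\to S^{U'}$ is a $G$-map and
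$f^*b_{U'}=\alpha\, b_U$, then
\begin{equation}\label{eq:tomdieck}
\chi(\alpha)=\deg(f^G)\cdot2^{\,b'-b+c'-c}.
\end{equation}
Here we have used that the fixed sets of $j$ and of $G$ coincide in these representations.

\section{The Middle of the Lattice Path}\label{sec:A}

Write $\bH=\C\oplus\C j$, and let $\pi_+$ and $\pi_-$ be the projections onto the two
summands. They commute with left multiplication by $\C$, and they satisfy
\begin{equation}\label{eq:proj}
\pi_\mp(ju)=j\,\pi_\pm(u).
\end{equation}
For $t\in[-1,1]\subset\tR$, set
\[
E_t=\begin{cases}\C&\text{if }t\geq1/2,\\ 0&\text{if }|t|<1/2,\\ \C j&\text{if }t\leq-1/2.
\end{cases}
\]
Let $A$ be the $G$-invariant subspace of $[-1,1]_+\wedge S^{\bH}$ consisting of the basepoint
and the pairs $(t,u)$ with $u\in E_t$. Up to equivalence, this is the space $A_1$ of
\cite[Section 7]{DSS}.

\begin{lemma}\label{lem:A}
If $Y$ is forked, there is a morphism $\Sigma^{-(\mb(Y)/2)\bH}A\to\SWF(Y)$ which is an
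equivalence on $S^1$-fixed sets. In particular, it is odd.
\end{lemma}

\begin{proof}
We construct a $G$-map $S^{r\bH}\wedge A\to\Hty(\ell)$. By hypothesis and symmetry, there is a
point $k\in\ell_+$ with $\wt(k)>-2\mb(Y)$ such that every vertex and edge between $\ell_0$ and
$k$ has weight at least $-2\mb(Y)$. The sphere over $k$ therefore contains
$S^{r\bH\oplus\C}$ as a standard $S^1$-subsphere. Likewise, each sphere and cylinder between
$\ell_0$ and $k$ contains a standard copy of $S^{r\bH}$.

Over $t=0$, we take the inclusion of $S^{r\bH}$ over the midpoint of $\ell_0$. This is a
$G$-map. As $t$ runs from $0$ to $1/2$, we slide this sphere along the path until it reaches
$k$. Over each $t\in[1/2,1]$, we take the inclusion of $S^{r\bH\oplus\C}$ into the sphere over
$k$. This defines an $S^1$-map on the part with $t\geq0$, and we extend it to $t\leq0$ by
requiring it to commute with $j$.

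The $S^1$-fixed sets of the source and the target are both an interval with a disjoint
basepoint, and the map is a $G$-equivalence between them. Now suspend by $(h/4)\bH$, note
that $r+h/4=-\mb(Y)/2$, and apply Theorem~\ref{thm:DSS}.
\end{proof}

\section{$K$-Theory over the Cube}\label{sec:cube}

Put $Q=[-1,1]^n\subset n\tR$. The space $A^{\wedge n}$ is the subspace of
$Q_+\wedge S^{n\bH}$ consisting of the basepoint and the pairs $(t,u)$ with $u_i\in E_{t_i}$
for all $i$. Its $G$-fixed set is the copy of $S^0$ given by $t=0$ and $u=0$. For
$x\in\tK(A^{\wedge n})$, we write $x_0\in R(G)$ for the restriction of $x$ to this $S^0$. The
goal of this section is the following.

\begin{proposition}\label{prop:div}
For every $n\geq1$ and $x\in\tK(A^{\wedge n})$, the integer $\chi(x_0)$ is divisible by
$2^{\lceil n/2\rceil}$.
\end{proposition}

\subsection{Quaternionic spheres over the faces}
Assume for now that $n=2m$. We regard elements of $\bH^m$ as row vectors, and identify
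$\bH^l$ with the span of the first $l$ coordinates. Right multiplication by a quaternionic
matrix commutes with the action of $G$.

\begin{lemma}\label{lem:matrix}
There is an $m\times n$ quaternionic matrix $\lambda$ with the following property. For every
$l\leq m$, every set $I\subset\{1,\dots,n\}$ with $|I|=2l$, and all signs
$(\epsilon_i)_{i\in I}$, the map
\[
u\longmapsto\bigl(\pi_{\epsilon_i}((u\lambda)_i)\bigr)_{i\in I}
\]
is injective on $\bH^l$.
\end{lemma}

\begin{proof}
For fixed $l$, $I$, and $(\epsilon_i)$, this is a map between real vector spaces of dimension
$4l$. Its determinant is a polynomial in the real coordinates of $\lambda$. As there are only
finitely many such polynomials, it suffices to show that none of them is identically zero.

A column $v\in\bH^l$ defines a functional $u\mapsto\pi_\epsilon(uv)$, which is linear for left
multiplication by $\C$. If this functional vanishes, then \eqref{eq:proj} shows that
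$u\mapsto\pi_{-\epsilon}(uv)$ vanishes too, and so $v=0$. By counting real dimensions, every
left $\C$-linear functional from $\bH^l$ to the line $\pi_\epsilon(\bH)$ arises from some $v$.
We can therefore choose the $2l$ columns indexed by $I$ so that their functionals are linearly
independent. The determinant is then nonzero.
\end{proof}

Fix such a $\lambda$, and let $\varphi(s)=\max\{0,2|s|-1\}$. For $t\in Q$, define
$L_t\colon\bH^m\to\bH^n$ by
\[
L_t(u)_i=\varphi(t_i)\,\pi_{\operatorname{sign}(t_i)}\bigl((u\lambda)_i\bigr),
\]
where the right-hand side is zero for $|t_i|\leq1/2$. This depends continuously on $t$, and
$L_t(u)_i\in E_{t_i}$. The maps $L_t$ commute with $S^1$, and \eqref{eq:proj} gives
$L_{-t}(ju)=jL_t(u)$. By Lemma~\ref{lem:matrix},
\begin{equation}\label{eq:inj}
L_t\text{ is injective on }\bH^l\text{ if at least $2l$ coordinates of $t$ are }\pm1 .
\end{equation}

Give $S(m\tC)=S^{n-1}$ the antipodal cell structure with two cells in each dimension, so that
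its $(2e-1)$-skeleton is $S(e\tC)$. The antipodal action on the cubical complex $\partial Q$
is also free. Equivariant cellular approximation, applied to radial projection, gives an
equivariant cellular map
\[
g\colon S(m\tC)\to\partial Q .
\]
If $y\in S(e\tC)$, then $g(y)$ lies in a face of dimension at most $2e-1$. Hence at least
$2(m-e)$ of its coordinates are $\pm1$.

For $1\leq e\leq m$, define subspaces of $S(m\tC)_+\wedge S^{m\bH}$ by
\[
F_e=\bigcup_{d=1}^{e}S(d\tC)_+\wedge S^{(m-d)\bH}.
\]
Let $F_0$ be the basepoint, and put $F=F_m$. By \eqref{eq:inj}, the maps $L_{g(y)}$ for
$y\in S(d\tC)$ form a compact family of linear injections on $\bH^{m-d}$. They therefore
extend continuously to the point at infinity, and we obtain a $G$-map
\begin{equation}\label{eq:psi}
\psi\colon F\to A^{\wedge n},\qquad\psi(y,u)=\bigl(g(y),L_{g(y)}(u)\bigr).
\end{equation}

\subsection{The $K$-theory of $F$}
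The locus $u=0$ is a copy of $S(m\tC)_+$ in $F$. Let
\[
\rho\colon\tK(F)\to K_G(S(m\tC))=R(G)/(w^m)
\]
be the restriction map.

\begin{lemma}\label{lem:F}
The image of $\rho$ is generated by the classes $w^{e-1}z^{m-e}$ for $1\leq e\leq m$.
\end{lemma}

\begin{proof}
Fix $e$, and let $U_e=(e-1)\tC\oplus(m-e)\bH$. Write a point of $S(m\tC)$ as $y=(y',y'')$,
where $y'$ consists of the first $e-1$ complex coordinates. A point $(y,u)\in F$ lies in
$F_{e-1}$ exactly when $y''=0$, and otherwise $u\in\bH^{m-e}$. Hence
\[
c_e(y,u)=\bigl(y'/|y''|,\ u\bigr)
\]
defines a $G$-map $c_e\colon F/F_{e-1}\to S^{U_e}$. Put $\tau_e=c_e^*(b_{U_e})$.

On $F_e\setminus F_{e-1}$, the vector $y''$ is a nonzero element of $\tC$. The map
$(y,u)\mapsto\bigl(y''/|y''|,\ c_e(y,u)\bigr)$ gives a $G$-homeomorphism
\[
F_e/F_{e-1}\cong S(\tC)_+\wedge S^{U_e}.
\]
By Bott periodicity and \eqref{eq:gysin}, the $R(G)$-module $\tK(F_e/F_{e-1})$ is generated by
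the restriction of $\tau_e$.

Suppose a class in $\tK(F)$ vanishes on $F_{e-1}$. It lifts to $\tK(F/F_{e-1})$, so after
subtracting a multiple of $\tau_e$ it vanishes on $F_e$. By induction on $e$, the images of
$\tau_1,\dots,\tau_m$ generate $\tK(F)$.

It remains to compute $\rho(\tau_e)$. On the locus $u=0$, the map $c_e$ is
$y\mapsto(y'/|y''|,0)$. The maps $y\mapsto\bigl(y'/(|y''|+s),0\bigr)$ for $0\leq s\leq1$ give
an equivariant homotopy to a map into $U_e$, which contracts linearly to the origin. Thus
$\rho(\tau_e)=\Lambda_{-1}(U_e)=w^{e-1}z^{m-e}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:div}]
First let $n=2m$. The restriction of $\psi$ to $S(m\tC)_+$ factors through
$Q_+\subset A^{\wedge n}$, and $Q$ contracts equivariantly to its center. Hence
$\rho(\psi^*x)$ is the image of $x_0$ in $R(G)/(w^m)$. By Lemma~\ref{lem:F}, $x_0$ lies in
the ideal
\[
(z^{m-1},\ wz^{m-2},\ \dots,\ w^{m-1})\subset R(G).
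\]
It follows that $2^{m-1}$ divides $\chi(x_0)$.

Now let $n$ be arbitrary. For each $s\geq1$, apply the previous paragraph to the $2s$-fold
external power of $x$, which lies in $\tK(A^{\wedge2ns})$. This shows that $2^{ns-1}$ divides
$\chi(x_0)^{2s}$. Letting $s\to\infty$, we find that the $2$-adic valuation of $\chi(x_0)$ is
at least $n/2$, and hence at least $\lceil n/2\rceil$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proposition}\label{prop:level}
If there is an odd morphism $\Sigma^{p\bH}A^{\wedge n}\to S^{q\tR}$ with $q\geq0$, then
$q\geq n+2p$.
\end{proposition}

\begin{proof}
Replacing the morphism by its smash square doubles $n$, $p$, and $q$, so we may assume that
$q$ is even. Since a morphism exists, $p$ is an integer. After suspending, we may represent it
by a $G$-map
\[
f\colon S^U\wedge A^{\wedge n}\to S^{U'},
\]
where
\[
U=\C^a\oplus b\tC\oplus(c+p)\bH\qquad\text{and}\qquad U'=\C^a\oplus(b+q/2)\tC\oplus c\bH .
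\]
Write $f^*b_{U'}=b_U\cdot x$ with $x\in\tK(A^{\wedge n})$. Applying \eqref{eq:tomdieck} to the
restriction of $f$ to $S^U\wedge S^0$ gives
\[
\chi(x_0)=\deg(f^G)\cdot2^{\,q/2-p}.
\]
The degree is odd, so Proposition~\ref{prop:div} gives $q/2-p\geq n/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the boundary is disconnected, we remove neighborhoods of $n-1$ arcs to make it a connected
sum. We then perform spin surgeries on loops to make $b_1(W)=0$. Neither step changes $b^+$ or
$\sigma$. Removing a ball turns $W$ into a spin cobordism from $Y_1\#\cdots\#Y_n$ to $S^3$.

Smash together the morphisms of Lemma~\ref{lem:A}, and compose with those of (F2) and (F1).
The result is an odd morphism
\[
\Sigma^{p\bH}A^{\wedge n}\to S^{b^+(W)\tR},\qquad
p=-\frac{\sigma(W)}{16}-\frac12\sum_{i=1}^n\mb(Y_i).
\]
The theorem follows from Proposition~\ref{prop:level}.
\end{proof}

\begin{remark}\label{rem:kappa}
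The relations $w^2=zw=2w$ show that $w\alpha=\chi(\alpha)w$ for all $\alpha\in R(G)$. In the
notation of \cite{ManInt}, Proposition~\ref{prop:div} therefore says that
$\kappa(A^{\wedge n})\geq2\lceil n/2\rceil$. A projective AR homology sphere with
$\delta+\mb\geq1$ is forked. Combining Lemma~\ref{lem:A} with the upper bound of
\cite[Corollary 1.4]{DSS}, we obtain
\[
\kappa(Y_1\#\cdots\#Y_n)=2\lceil n/2\rceil-\sum_{i=1}^n\mb(Y_i)
\]
for any number of such spheres.
\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Exotic $\R^4$'s}\label{sec:taylor}
We first recall the standard construction of $\cR_k$; see \cite[Section 9.4]{GS}. Let
$P=N(2k)$. By Casson's theorem \cite{Casson}, a hyperbolic basis of $H_2(P)$ is represented by
two Casson handles attached to a $4$-ball along a zero-framed Hopf link. Let
$\mathcal{U}\subset\operatorname{int}P$ be the interior of this union. A Casson handle embeds
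in a standard $2$-handle, so $\mathcal{U}$ also has an orientation-preserving smooth embedding
in $S^2\times S^2$. By Freedman's theorem \cite{Freedman}, $\mathcal{U}$ is homeomorphic to
$S^2\times S^2$ minus a point.

Choose a topological collar $S^3\times[0,\infty)$ of the end of $\mathcal{U}$. For $s\geq0$,
let $C_s$ be the complement in $\mathcal{U}$ of $S^3\times(s,\infty)$. This compact set lies in
both $P$ and $S^2\times S^2$, and carries $H_2$ of each. By the Mayer--Vietoris and van Kampen
theorems:
\begin{enumerate}
\item $P\setminus\operatorname{int}C_s$ is a simply connected topological homology cobordism
from $S^3$ to $\partial P$;
\item $D_s=(S^2\times S^2)\setminus\operatorname{int}C_s$ is contractible with boundary $S^3$,
and hence is a topological ball \cite{Freedman}.
\end{enumerate}
We define $\cR_k=\operatorname{int}D_0$, with the smooth structure and orientation inherited
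from $S^2\times S^2$.

\begin{proof}[Proof of Theorem~\ref{thm:taylor}]
Each $\cR_{k_i}$ lies in $S^2\times S^2$, so it has $\gamma\leq1$. Subadditivity \cite{Taylor}
gives the upper bound $n$.

For the lower bound, we use a superscript $i$ for the sets associated to $P^i=N(2k_i)$. Form
the end sum along rays that miss the balls $D_1^i$. Let $K$ be a compact connected
codimension-zero submanifold of the end sum which contains all the $D_1^i$ in its interior.
Suppose $K$ embeds smoothly in a closed spin manifold $N$ of signature zero. We may assume
that $N$ is connected and, after reversing its orientation if necessary, that the embedding
preserves orientation.

The open set $O^i=S^3\times(1,2)\subset\mathcal{U}^i$ is equal both to
$\operatorname{int}D^i_1\setminus D^i_2$ and to $\operatorname{int}C^i_2\setminus C^i_1$. It is
thus smoothly embedded in both $N$ and $P^i$. Gluing along these open sets, we form
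\[
W=\Bigl(N\setminus\bigcup_iD^i_2\Bigr)\ \cup\ \bigcup_i\bigl(P^i\setminus C^i_1\bigr).
\]
This is a compact, connected, oriented smooth manifold, and its boundary is the disjoint union
of the $-\Sigma(2,3,12k_i-1)$.

Topologically, $W$ is obtained from $N$ by deleting $n$ open balls and attaching a homology
cobordism to each of the resulting spheres. Hence $b^+(W)=b^+(N)$ and $\sigma(W)=0$. Moreover,
$H^2(W;\Z/2)$ injects into the cohomology of the spin submanifold $N\setminus\bigcup_iD_2^i$,
so $W$ is spin. Theorem~\ref{thm:main} now gives
\[
\tfrac12b_2(N)=b^+(W)\geq n .\qedhere
\]
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
The Milnor fiber $M(2,3,11)$ has $b^+=2$ and $\sigma=-16$, and its boundary is the homology
sphere $\Sigma(2,3,11)$. The case $k=0$ is Furuta's theorem. For $k\geq1$, the complement $W$
of the $k$ copies is connected and spin, with
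\[
b^+(W)=b^+(X)-2k\qquad\text{and}\qquad\sigma(W)=-16(p-k).
\]
Theorem~\ref{thm:main} gives $b^+(X)-2k\geq k+2(p-k)$, as claimed. If $k\geq p\geq0$, then
$b_2(X)=2b^+(X)+16p\geq22p=\frac{11}{8}|\sigma(X)|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:genus}]
If a spin filling of $\#^n\Sigma(2,3,11)$ has $b^+=b^-=m$, then Theorem~\ref{thm:main},
applied with the reversed orientation, gives $m\geq n$. This applies in particular to any
smoothing of $\Delta_n\#m(S^2\times S^2)$. Conversely, the boundary connected sum of $n$
copies of $-N(2)$ is a simply connected spin filling with $m=n$. By statement (1) of
Section~\ref{sec:taylor}, it is homeomorphic to $\Delta_n\#n(S^2\times S^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
The knot $P(-3,5,7)$ has Alexander polynomial one, so it is topologically slice \cite{FQ}.
Suppose that its $n$-fold sum bounds a null-homologous smooth disk in punctured
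$\#^m(S^2\times S^2)$. The double cover $W$ branched along this disk is spin, with $b_2(W)=4m$
and with signature equal to that of the knot, which is zero; see \cite{MMP}. For one of its
orientations, $W$ has boundary $-\#^n\Sigma(3,5,7)$. Theorem~\ref{thm:main} gives $2m\geq n$.
\end{proof}

\begin{thebibliography}{HLSX}

\bibitem[BE]{BE} \v{Z}.~Bi\v{z}aca and J.~Etnyre, \emph{Smooth structures on collarable ends
of $4$-manifolds}, Topology \textbf{37} (1998).

\bibitem[Br]{Bryan} J.~Bryan, \emph{Seiberg--Witten theory and $\Z/2^p$ actions on spin
$4$-manifolds}, Math. Res. Lett. \textbf{5} (1998).

\bibitem[CK]{CK} M.~B.~Can and \c{C}.~Karakurt, \emph{Calculating Heegaard-Floer homology by
counting lattice points in tetrahedra}, Acta Math. Hungar. \textbf{144} (2014).

\bibitem[Ca]{Casson} A.~Casson, \emph{Three lectures on new infinite constructions in
$4$-dimensional manifolds}, in: \`A la recherche de la topologie perdue, Progr. Math.
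\textbf{62}, Birkh\"auser, 1986.

\bibitem[CN]{CN} A.~Conway and M.~Nagel, \emph{Stably slice disks of links}, J. Topol.
\textbf{13} (2020).

\bibitem[DLM]{DLM} A.~Daemi, X.~Liu, and M.~Miller Eismeier, \emph{Instantons, indefinite
$4$-manifolds, and Dehn surgery}, arXiv:2608.27904.

\bibitem[DSS]{DSS} I.~Dai, H.~Sasahira, and M.~Stoffregen, \emph{Lattice homology and
Seiberg-Witten Floer spectra}, arXiv:2309.01253.

\bibitem[Fr]{Freedman} M.~H.~Freedman, \emph{The topology of four-dimensional manifolds},
J. Differential Geom. \textbf{17} (1982).

\bibitem[FQ]{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton
University Press, 1990.

\bibitem[Fu]{Furuta} M.~Furuta, \emph{Monopole equation and the $\frac{11}{8}$-conjecture},
Math. Res. Lett. \textbf{8} (2001).

\bibitem[GM]{GM} R.~E.~Gompf and T.~S.~Mrowka, \emph{Irreducible $4$-manifolds need not be
complex}, Ann. of Math. \textbf{138} (1993).

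\bibitem[GS]{GS} R.~E.~Gompf and A.~I.~Stipsicz, \emph{$4$-manifolds and Kirby calculus},
Grad. Stud. Math. \textbf{20}, Amer. Math. Soc., 1999.

\bibitem[Ha]{Hakamada} E.~Hakamada, \emph{On intersection forms of spin $4$-manifolds with AR
homology sphere boundary}, arXiv:2609.35931.

\bibitem[HLSX]{HLSX} M.~J.~Hopkins, J.~Lin, X.~D.~Shi, and Z.~Xu, \emph{Intersection forms of
spin $4$-manifolds and the $\Pin(2)$-equivariant Mahowald invariant}, Comm. Amer. Math. Soc.
\textbf{2} (2022).

\bibitem[KMT]{KMT} H.~Konno, J.~Miyazawa, and M.~Taniguchi, \emph{Involutions, knots, and
Floer $K$-theory}, arXiv:2110.09258.

\bibitem[M1]{ManSWF} C.~Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type of
three-manifolds with $b_1=0$}, Geom. Topol. \textbf{7} (2003).

\bibitem[M2]{ManInt} C.~Manolescu, \emph{On the intersection forms of spin four-manifolds with
boundary}, Math. Ann. \textbf{359} (2014).

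\bibitem[MMP]{MMP} C.~Manolescu, M.~Marengon, and L.~Piccirillo, \emph{Relative genus bounds
in indefinite four-manifolds}, Math. Ann. \textbf{390} (2024).

\bibitem[Mat]{Matsumoto} Y.~Matsumoto, \emph{On the bounding genus of homology $3$-spheres},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{29} (1982).

\bibitem[N]{Nemethi} A.~N\'emethi, \emph{On the Ozsv\'ath--Szab\'o invariant of negative
definite plumbed $3$-manifolds}, Geom. Topol. \textbf{9} (2005).

\bibitem[Sa]{Saveliev} N.~Saveliev, \emph{Invariants for homology $3$-spheres}, Encyclopaedia
Math. Sci. \textbf{140}, Springer, 2002.

\bibitem[Ta]{Taylor} L.~R.~Taylor, \emph{An invariant of smooth $4$-manifolds}, Geom. Topol.
\textbf{1} (1997).

\bibitem[Tw]{Tweedy} E.~Tweedy, \emph{Heegaard Floer homology and several families of
Brieskorn spheres}, Topology Appl. \textbf{160} (2013).

\bibitem[U]{Ue} M.~Ue, \emph{$10/8$-inequality for a spin $4$-orbifold with boundary and its
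application}, arXiv:2611.31778.

\end{thebibliography}
\end{document}
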